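\documentclass[10pt]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.3cm]{geometry}
\usepackage[colorlinks,linktocpage]{hyperref}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{construction}[thm]{Construction}
\newtheorem{notation}[thm]{Notation}
\newtheorem{ex}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\D}{\mathbb D}
\newcommand{\Acris}{A_{\mathrm{cris}}}
\newcommand{\QZ}{\Q_p/\Z_p}
\newcommand{\mup}{\mu_{p^\infty}}
\newcommand{\m}{\mathfrak m}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}

\title{\textbf{The crystalline Dieudonn\'e functor is not faithful}}
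\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that for every prime $p$, Grothendieck's crystalline Dieudonn\'e functor on $p$-divisible groups over a general base of characteristic $p$ is not faithful, even up to isogeny, and that the Dieudonn\'e crystal does not determine the isogeny class of a $p$-divisible group. Both facts come from a theorem on divided power thickenings: every $\F_p$-algebra is a direct summand of a semiperfect algebra $S$ whose universal divided power thickening $\Acris(S)$ is the ring of Witt vectors $W(S)$. We also determine which homomorphisms become invisible to the crystal after enlarging the base ring, and for which pairs of $p$-divisible groups over an irreducible scheme faithfulness survives every base change. Finally, for every $n$ we find a finite local ring over which the Dieudonn\'e functor kills a homomorphism $\Z/p^n\to\mu_{p^n}$ of order $p^n$.
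\end{abstract}

\tableofcontents

\section{Introduction and motivation.}

\subsection{$p$-divisible groups and their crystals.}

Let $k$ be a perfect field of characteristic $p$. Classical Dieudonn\'e theory identifies $p$-divisible groups over $k$ with finite free $W(k)$-modules carrying two semilinear operators $F$ and $V$ whose product is $p$. Grothendieck \cite{Gr71,Gr74} outlined an extension of this theory to an arbitrary $\F_p$-scheme $X$, and the construction was carried out in \cite{MM,BBM}. It assigns to a $p$-divisible group $G$ over $X$ its \textbf{Dieudonn\'e crystal} $\D(G)$. This is a compatible system of vector bundles on all divided power thickenings of $X$-schemes, again with operators $F$ and $V$. For two $p$-divisible groups we get a map
\begin{equation}\label{themap}
\Hom_X(G,H)\longrightarrow\Hom(\D(H),\D(G)).
\end{equation}
Grothendieck asked whether $\D$ is fully faithful, and proposed a description of its essential image \cite[p.~108, Probl\`eme 1]{Gr74}.

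The map \eqref{themap} is bijective over many bases. This was proved by Berthelot and Messing for normal, locally irreducible schemes which locally have a $p$-basis \cite{BM}, and by de Jong and Messing for excellent local complete intersections \cite{dJM}. For schemes of finite type over a field with a finite $p$-basis, de Jong showed that it is bijective after inverting $p$ \cite{dJ}. Some hypothesis is needed for surjectivity, which fails over $k[x,y]/(x,y)^2$ by an example of Berthelot and Ogus \cite{BO83}; see \cite[\S3]{Lau18b}.

Injectivity is a much more robust property. If $\D(f)=0$, then $f$ vanishes at every point of $X$, and hence on $X_{\mathrm{red}}$. By the rigidity of $p$-divisible groups \cite[\S1.1]{Ka}, it follows that $f=0$ when the nilradical of $X$ is locally a nilpotent ideal. This covers reduced schemes and locally noetherian schemes. It does not cover the rings on which crystalline theory is now usually built, namely the \textbf{semiperfect} ones, whose Frobenius is surjective. Over a non-reduced semiperfect ring $R$, the group
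$$
\Hom_R(\QZ,\mup)=\varprojlim_n\mu_{p^n}(R)
$$
is nonzero, and all of its elements vanish over $R_{\mathrm{red}}$. Nevertheless, Scholze and Weinstein proved that \eqref{themap} is injective, and bijective after inverting $p$, over every $f$-semiperfect ring \cite[Theorem 4.1.4]{SW}. Lau extended this to iso-balanced semiperfect rings \cite{Lau18a}, and then to all $F$-finite schemes on which the kernel of Frobenius is locally a nilpotent ideal \cite{Lau18b}. Quasisyntomic bases are covered by the work of Ansch\"utz and Le Bras \cite{ALB}.

To our knowledge, the remaining part of Grothendieck's question on morphisms, whether $\D$ is faithful over every base, has stayed open. We show that the answer is negative.

\begin{thm}\label{main}
Let $p$ be any prime.
\begin{enumerate}
\item There is a semiperfect local ring $S$ with residue field $\F_p$, and a homomorphism $f:\QZ\to\mup$ of infinite order over $S$, such that $\D(f)=0$.
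\item There is an affine $\F_p$-scheme carrying two $p$-divisible groups of height $2$ which are not isogenous, but whose Dieudonn\'e crystals are isomorphic, compatibly with $F$, $V$ and the Hodge filtrations.
\end{enumerate}
\end{thm}

The reason for this has nothing to do with $p$-divisible groups. A semiperfect ring $R$ has a universal $p$-complete divided power thickening, Fontaine's ring $\Acris(R)$, and a crystal on $R$ is determined by its value there. The ring of Witt vectors is another divided power thickening, so there is a surjection
$$
\beta:\Acris(R)\longrightarrow W(R).
$$
For a perfect ring this is an isomorphism. For the familiar non-reduced rings, such as $\F_p[x^{1/p^\infty}]/(x)$, its kernel is large, and the periods of the homomorphisms $\QZ\to\mup$ all lie in this kernel. Our second theorem says that the entire kernel can be destroyed without losing any part of the base ring.

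\begin{thm}\label{structure}
Every $\F_p$-algebra $R$ is a subring of a semiperfect ring $S$ with the following properties.
\begin{enumerate}
\item $R$ is a direct summand of $S$ as an $R$-module.
\item For every $s\in S$, we have $s^{p^e}\in R$ for some $e$.
\item The map $\beta:\Acris(S)\to W(S)$ is an isomorphism.
\end{enumerate}
\end{thm}

In particular, the natural map $W(S^\flat)\to\Acris(S)$ need not be injective; its kernel can be the whole kernel of $W(S^\flat)\to W(S)$. Theorem \ref{structure} also lets us say exactly how much of faithfulness remains true over arbitrary bases.

\begin{thm}\label{criterion}
\leavevmode
\begin{enumerate}
\item Let $f$ be a homomorphism of $p$-divisible groups over an $\F_p$-algebra $R$. There is an injective ring map $R\to S$ with $\D(f_S)=0$ if and only if the value of $\D(f)$ on $W_m(R)$ is zero for every $m$.
\item Let $G$ and $H$ be $p$-divisible groups over an irreducible $\F_p$-scheme $X$. The map \eqref{themap} is injective after every base change $Y\to X$ if and only if at least one of $G$ and $H^\vee$ has connected fibers.
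\end{enumerate}
\end{thm}

The positive direction of part 2 is a short deduction from the theory of displays of Zink \cite{Zi} and Lau \cite{Lau13}. What is new is that this condition is necessary.

The ring in Theorem \ref{main}(1) cannot be noetherian. At each finite level, however, the phenomenon already occurs over finite rings.

\begin{thm}\label{finite}
For every $n\geq1$ there is a finite local $\F_p$-algebra $C$ with the following properties.
\begin{enumerate}
\item There is a homomorphism $f_n:\Z/p^n\to\mu_{p^n}$ over $C$, of order exactly $p^n$, with $\D(f_n)=0$.
\item There is a homomorphism $g$ of $p$-divisible groups over $C$ which is not divisible by $p$, and such that $\D(g)$ is zero modulo $p^n$.
\end{enumerate}
\end{thm}

Here is the idea behind Theorem \ref{structure}. We never compute a divided power envelope. Instead, we look for equations in $S$ which force relations in every thickening of $S$, and we apply them to the universal one. For an element $r$ with $r^{p^n}=0$, the equation is
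\begin{equation}\label{equation}
V^n[r]=[u_1]+\dots+[u_M]\qquad\text{in }W_{n+1}(S),
\end{equation}
where each $u_i$ is a product of $n+1$ elements with vanishing $p^n$-th power. For $n=1$, it forces every lift of $r$ to a divided power thickening of characteristic $p$ to have vanishing $p$-th power. This gives $\Acris(S)/p=S$. For general $n$, it then forces the $n$-th graded piece of the $p$-adic filtration on $\Acris(S)$ to agree with that of $W(S)$. The main point is that \eqref{equation} can always be solved in a split extension of the base ring.

\begin{rem}
The case $n=1$ of \eqref{equation} is a variant of the example of Koblitz
$$
k[x_1,\dots,x_6]/(x_1^p,\dots,x_6^p,\ x_1x_2+x_3x_4+x_5x_6),
$$
whose maximal ideal has no divided powers and which does not lift modulo $p^2$; see \cite[\S3]{BO78}. Lemma \ref{charp} below is essentially his computation. To solve \eqref{equation} for all $n$, we combine two other known ideas. One is the calculation which identifies the kernel of Frobenius on the Witt vectors with the divided power additive group \cite[\S3.4]{BL}. The other is the argument in Fedder's criterion for $F$-purity \cite{Fe}. We give both in full.
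\end{rem}

\begin{rem}
Lau's divided Dieudonn\'e crystals \cite{Lau18b} add a divided Frobenius to $\D(G)$, and a map between them is determined by the underlying map of modules. So that functor is not faithful over the ring of Theorem \ref{main}(1) either. Gardner and Madapusi \cite{GM} classify $p$-divisible groups over all bases by vector bundles on the syntomification, which is a derived stack. Theorem \ref{main} shows that ordinary crystals cannot replace these bundles, whatever additional structure is put on them.
\end{rem}

\subsection{Notations and terminology.}

We fix a prime $p$; the case $p=2$ is allowed. Rings are commutative and unital. For an ideal $\mathfrak a$ of an $\F_p$-algebra and a power $q$ of $p$, the ideal generated by the $q$-th powers of the elements of $\mathfrak a$ is written $\mathfrak a^{[q]}$. For an $\F_p$-algebra $R$, we write $R^\flat$ for the inverse limit of $R$ along Frobenius. It is a perfect ring, and $R^\flat\to R$ is surjective if $R$ is semiperfect.

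We write $W_m(R)$ for the Witt vectors of length $m$, $[a]$ for the Teichm\"uller representative of $a$, and $V$ for the Verschiebung. The $p$-adic valuation on $\Q$ is $v_p$.

A ring map $R\to S$ is \textbf{split} if it has an $R$-linear retraction. Split maps are injective, and they are stable under base change.

The Cartier dual of a $p$-divisible group $G$ is $G^\vee$. The restriction of a homomorphism $f:G\to H$ to $p^n$-torsion is $f[p^n]$. Since multiplication by $p$ is an epimorphism of $G$, the $\Z_p$-module $\Hom(G,H)$ is torsion-free. We write it additively.

\section{Preliminaries.}

\subsection{Divided power thickenings.}

\begin{defn}
Let $R$ be an $\F_p$-algebra. A \textbf{divided power (pd) thickening} of $R$ is a surjection $B\to R$ from a ring in which $p$ is nilpotent, together with divided powers $\gamma_j$ on its kernel such that $\gamma_j(p)=p^j/j!$ for all $j\geq 1$.
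\end{defn}

If $B$ is a pd thickening of $R$ and $m\geq1$, then the ideal $p^mB$ is stable under the divided powers, so $B/p^m$ is again a pd thickening of $R$.

\begin{ex}
For every $\F_p$-algebra $R$, the map $W_m(R)\to R$ is a pd thickening killed by $p^m$, with $\gamma_j(Vx)=\frac{p^{j-1}}{j!}V(x^j)$. It is functorial in $R$. In $W(R)$ we have
\begin{equation}\label{multp}
p^n\cdot(r_0,r_1,\dots)=V^n(r_0^{p^n},r_1^{p^n},\dots).
\end{equation}
So for semiperfect $R$ we have $p^nW(R)=V^nW(R)$ and $W(R)/p^m=W_m(R)$.
\end{ex}

For a semiperfect ring $R$, the ring $\Acris(R)$ is the $p$-adic completion of the divided power envelope of the surjection $W(R^\flat)\to R$, formed compatibly with the divided powers on $p$. Its universal property is due to Fontaine \cite[\S2.2]{Fo}; see also \cite[Proposition 2.2.1]{Dr}.

\begin{prop}\label{fontaine}
Let $R$ be semiperfect. Then $\Acris(R)/p^m$ is the initial pd thickening of $R$ killed by $p^m$.
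\end{prop}

Applying this to the thickenings $W_m(R)$, we obtain the map $\beta:\Acris(R)\to W(R)$. It extends the natural surjection $W(R^\flat)\to W(R)$ and commutes with the projections to $R$.

\subsection{The Dieudonn\'e functor.}

We work with the big crystalline site over $\Z_p$, as in \cite{BBM}. A quasi-coherent crystal $\mathcal M$ on $\Spec R$ has a value $\mathcal M_B$ on each pd thickening $B$ of each $R$-algebra. This value is a $B$-module, and its formation commutes with base change along maps of pd thickenings. A map of crystals is zero if all of its values are.

\begin{lem}\label{test}
Let $R$ be semiperfect. A map of quasi-coherent crystals on $\Spec R$ is zero if its value on $\Acris(R)/p^m$ is zero for every $m$.
\end{lem}

\begin{proof}
Let $B$ be a pd thickening of an $R$-algebra $R'$, killed by $p^m$. Then $B\times_{R'}R$ is a pd thickening of $R$ killed by $p^m$. Proposition \ref{fontaine} gives a map of pd thickenings $\Acris(R)/p^m\to B$ over $R\to R'$, and the value on $B$ is obtained by base change along it.
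\end{proof}

We need only the following formal properties of the Dieudonn\'e functor. They are proved in \cite[\S3.1, \S3.3, \S5.3]{BBM}.

\begin{prop}\label{formal}
\leavevmode
\begin{enumerate}
\item $\D$ is an additive contravariant functor from $p$-divisible groups to finite locally free crystals. It commutes with base change, and the rank of $\D(G)$ is the height of $G$.
\item $\D$ is also defined on finite locally free commutative group schemes, compatibly with base change. For a $p$-divisible group $G$ there is a natural isomorphism $\D(G[p^n])\simeq\D(G)/p^n$.
\item For a $p$-divisible group $G$, the crystal $\D(G^\vee)$ is naturally dual to $\D(G)$. In particular, $\D(f)=0$ if and only if $\D(f^\vee)=0$.
\end{enumerate}
\end{prop}

The crystals of $\QZ$ and $\mup$ over $\F_p$ are free of rank one. We fix a generator of each, and we use the pull-backs of these generators over all $\F_p$-algebras.

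The next result is used only for the positive direction of Theorem \ref{criterion}(2). Lau \cite[Theorem C]{Lau13} proves that his display functor is an equivalence between $p$-divisible groups with connected fibers and nilpotent displays. The module underlying the display of $G$ is the value on $W(R)$ of the covariant Dieudonn\'e crystal $\D(G^\vee)$. In particular, we have the following.

\begin{prop}\label{displays}
Let $f$ be a homomorphism between two $p$-divisible groups with connected fibers over an $\F_p$-algebra. If $\D(f)=0$, then $f=0$.
\end{prop}

\section{Witt vectors and divided power thickenings.}

\subsection{Sums of Teichm\"uller representatives.}

In this subsection we show that a Witt vector of length $n+1$ whose components have vanishing $p^n$-th powers becomes, after a split extension, a sum of Teichm\"uller representatives of elements with vanishing $p^n$-th powers.

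\begin{notation}\label{sigma}
Given $M\geq1$, define polynomials $\sigma_j\in\Z[u_1,\dots,u_M]$ by
$$
[u_1]+\dots+[u_M]=(\sigma_0,\sigma_1,\dots).
$$
In terms of ghost components, this means that for all $j\geq0$,
\begin{equation}\label{ghost}
\sum_{i=0}^{j}p^i\sigma_i^{p^{j-i}}=u_1^{p^j}+\dots+u_M^{p^j}.
\end{equation}
The polynomial $\sigma_j$ is homogeneous of degree $p^j$. The first two are
\begin{equation}\label{sigma1}
\sigma_0=u_1+\dots+u_M,\qquad
\sigma_1=-(p-1)!\sum_{\alpha}\frac{u_1^{\alpha_1}\cdots u_M^{\alpha_M}}{\alpha_1!\cdots\alpha_M!},
\end{equation}
where $\alpha$ runs over the tuples with $\sum\alpha_i=p$ and $0\leq\alpha_i<p$.
\end{notation}

\begin{lem}\label{coefficient}
Let $n\geq1$ and $M=p^{n+1}-1$. The coefficient of $u_1u_2\cdots u_M$ in $(\sigma_0\sigma_1\cdots\sigma_n)^{p-1}$ is prime to $p$.
\end{lem}

\begin{proof}
We can compute this coefficient in $\Q[u_1,\dots,u_M]/(u_1^2,\dots,u_M^2)$. In this ring the right side of \eqref{ghost} vanishes for $j\geq1$. Therefore $\sigma_j=c_j\sigma_0^{p^j}$, where the rational numbers $c_j$ are defined by
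$$
c_0=1,\qquad p^jc_j=-\sum_{i=0}^{j-1}p^ic_i^{p^{j-i}}.
$$
We claim that $v_p(c_j)=-(p^j-1)/(p-1)$. This holds for $j=0$. If it holds for all indices less than $j$, then the $i$-th term of the sum has valuation
$$
e_i=i-\frac{p^j-p^{j-i}}{p-1}.
$$
For $i\leq j-2$ we have $e_i-e_{i+1}=p^{j-i-1}-1>0$. So the last term has strictly smaller valuation than the others, and
$$
j+v_p(c_j)=e_{j-1}=j-\frac{p^j-1}{p-1}.
$$
This proves the claim.

Since $(p-1)(1+p+\dots+p^n)=M$ and $\sigma_0^M=M!\,u_1\cdots u_M$, the coefficient we want is $M!\,(c_0\cdots c_n)^{p-1}$. By Legendre's formula,
$$
v_p(M!)=\sum_{i\geq1}\lfloor M/p^i\rfloor=\sum_{j=0}^n(p^j-1).
$$
By the claim, $(c_0\cdots c_n)^{p-1}$ has the opposite valuation.
\end{proof}

\begin{lem}\label{fedder}
Let $M=p^{n+1}-1$, and let $\m=(u_1,\dots,u_M)\subset\F_p[u_1,\dots,u_M]$. For every $e\geq1$,
$$
(\sigma_0\cdots\sigma_n)^{p^e-1}\notin\m^{[p^e]}.
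$$
\end{lem}

\begin{proof}
Write $h_e=(\sigma_0\cdots\sigma_n)^{p^e-1}$. The case $e=1$ follows from Lemma \ref{coefficient}, because the monomial ideal $\m^{[p]}$ does not contain $u_1\cdots u_M$.

Suppose that $h_e\notin\m^{[p^e]}$. Then the colon ideal $(\m^{[p^e]}:h_e)$ is a proper ideal containing $\m^{[p^e]}$, so it is contained in $\m$. The Frobenius of a polynomial ring is flat, and hence
$$
(\m^{[p^{e+1}]}:h_e^p)=(\m^{[p^e]}:h_e)^{[p]}\subset\m^{[p]}.
$$
As $h_1\notin\m^{[p]}$, we conclude that $h_{e+1}=h_1h_e^p$ does not lie in $\m^{[p^{e+1}]}$.
\end{proof}

\begin{construction}\label{universal}
Let $n\geq1$, $q=p^n$ and $M=p^{n+1}-1$. Consider the finite local rings
$$
\Lambda_n=\F_p[x_0,\dots,x_n]/(x_0^q,\dots,x_n^q),\qquad
E_n=\F_p[a_{i,l}\mid 1\leq i\leq M,\ 0\leq l\leq n]/(a_{i,l}^q).
$$
We define $\Lambda_n\to E_n$ as the composition
$$
\Lambda_n\longrightarrow\F_p[u_1,\dots,u_M]/\m^{[q]}\longrightarrow E_n,
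\qquad x_j\longmapsto\sigma_j,\qquad u_i\longmapsto a_{i,0}a_{i,1}\cdots a_{i,n}.
$$
The first map is well defined because $\sigma_j\in\m$, so that $\sigma_j^q\in\m^{[q]}$.
\end{construction}

\begin{prop}\label{split}
The map $\Lambda_n\to E_n$ is split.
\end{prop}

\begin{proof}
Every nonzero ideal of $\Lambda_n$ contains the socle element $(x_0\cdots x_n)^{q-1}$. By Lemma \ref{fedder} with $e=n$, this element has nonzero image in $\F_p[u_1,\dots,u_M]/\m^{[q]}$. So the first map in Construction \ref{universal} is injective. The second is injective because it takes distinct elements of the monomial basis to distinct elements of the monomial basis.

The ring $\Lambda_n$ is an artinian complete intersection, so it is injective as a module over itself. The injection $\Lambda_n\to E_n$ therefore has a $\Lambda_n$-linear retraction.
\end{proof}

\subsection{Saturated rings.}

\begin{defn}
Let $R$ be an $\F_p$-algebra and $n\geq1$.
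\begin{enumerate}
\item An element $r\in R$ is \textbf{$n$-decomposable} if there is an equality
$$
(0,\dots,0,r)=[u_1]+\dots+[u_M]\qquad\text{in }W_{n+1}(R),
$$
in which each $u_i$ is a product $a_{i,0}\cdots a_{i,n}$ of $n+1$ elements satisfying $a_{i,l}^{p^n}=0$.
\item The ring $R$ is \textbf{saturated} if it is semiperfect and, for all $n\geq1$, every $r\in R$ with $r^{p^n}=0$ is $n$-decomposable.
\end{enumerate}
\end{defn}

A ring map takes $n$-decomposable elements to $n$-decomposable elements.

\begin{prop}\label{existence}
For every $\F_p$-algebra $R$ there is a split map $R\to S$ to a saturated ring, such that every $s\in S$ satisfies $s^{p^e}\in R$ for some $e$.
\end{prop}

\begin{proof}
We consider two families of $R$-algebras.
\begin{itemize}
\item For each $r\in R$, take $R[T]/(T^p-r)$. It is split over $R$, and $r$ is a $p$-th power in it.
\item For each pair $(n,r)$ with $r^{p^n}=0$, take $R\otimes_{\Lambda_n}E_n$, where $\Lambda_n\to R$ sends $x_0,\dots,x_{n-1}$ to $0$ and $x_n$ to $r$. It is split over $R$ by Proposition \ref{split}, and $r$ is $n$-decomposable in it by construction.
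\end{itemize}
Let $R^+$ be the tensor product over $R$ of all these algebras, that is, the filtered colimit of their finite tensor products. Choose a retraction to $R$ for each factor. Each retraction sends $1$ to $1$, so their finite tensor products are compatible, and they define a retraction $R^+\to R$. Moreover, $R^+$ is generated as an $R$-algebra by elements having a $p^e$-th power in $R$ for some $e$. Hence all of its elements have this property.

Now put $R_0=R$, $R_{i+1}=R_i^+$ and $S=\varinjlim R_i$. The composite retractions $R_i\to R_{i-1}\to\dots\to R$ are compatible, so $R\to S$ is split. The statement about $p^e$-th powers passes to the union. Any element $r\in S$ lies in some $R_i$. It is a $p$-th power in $R_{i+1}$, and if $r^{p^n}=0$, then it is $n$-decomposable in $R_{i+1}$. So $S$ is saturated.
\end{proof}

\subsection{The universal thickening of a saturated ring.}

The next two lemmas describe what decomposability implies in a thickening. Both use the following lifts.

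\begin{notation}\label{lifts}
Let $B\to R$ be a surjection onto an $\F_p$-algebra, with kernel $I$. Let $r\in R$ be $n$-decomposable, and let $\widetilde r\in B$ be any lift of it. Choose lifts $\widetilde a_{i,l}\in B$ of the elements $a_{i,l}$, and put
$$
\widetilde u_i=\widetilde a_{i,0}\cdots\widetilde a_{i,n},\qquad s_j=\sigma_j(\widetilde u_1,\dots,\widetilde u_M).
$$
Then the elements $p$, $\ \widetilde a_{i,l}^{\,p^n}$, $\ s_0,\dots,s_{n-1}$ and $s_n-\widetilde r$ all lie in $I$.
\end{notation}

\begin{lem}\label{charp}
Let $B$ be a pd thickening of $R$ with $pB=0$, and let $r\in R$ be $1$-decomposable. Then every lift $\widetilde r\in B$ satisfies $\widetilde r^{\,p}=0$.
\end{lem}

\begin{proof}
Every $x\in I$ satisfies $x^p=p!\,\gamma_p(x)=0$. Hence $\gamma_p(xy)=x^p\gamma_p(y)=0$ for all $x,y\in I$.

Put $z_i=\widetilde u_i^{\,p}=\widetilde a_{i,0}^{\,p}\,\widetilde a_{i,1}^{\,p}$. This is a product of two elements of $I$, so $\gamma_p(z_i)=0$. Also $z_1+\dots+z_M=s_0^p=0$, because $s_0\in I$. By \eqref{sigma1} and the addition formula for $\gamma_p$,
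$$
\sigma_1(z_1,\dots,z_M)=-(p-1)!\Bigl(\gamma_p\bigl(\textstyle\sum_i z_i\bigr)-\sum_i\gamma_p(z_i)\Bigr)=0.
$$
On the other hand, $\sigma_1$ has integer coefficients and $pB=0$, so $\sigma_1(z_1,\dots,z_M)=s_1^p$. Finally $s_1^p=\widetilde r^{\,p}$, because $s_1-\widetilde r\in I$.
\end{proof}

\begin{lem}\label{power}
Let $B\to R$ be any surjection onto an $\F_p$-algebra, with kernel $I$, and let $r\in R$ be $n$-decomposable. Then every lift $\widetilde r\in B$ satisfies $p^n\widetilde r\in I^{n+1}$.
\end{lem}

\begin{proof}
Formula \eqref{ghost} gives
$$
p^ns_n=\sum_{i=1}^M\widetilde u_i^{\,p^n}-\sum_{j=0}^{n-1}p^js_j^{p^{n-j}}.
$$
Each $\widetilde u_i^{\,p^n}$ is a product of $n+1$ elements of $I$. For $j<n$, the term $p^js_j^{p^{n-j}}$ is a product of $j+p^{n-j}\geq n+1$ elements of $I$. So $p^ns_n\in I^{n+1}$. Since $p^n(s_n-\widetilde r)\in I^{n+1}$ as well, the lemma follows.
\end{proof}

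\begin{thm}\label{collapse}
If $S$ is saturated, then $\beta:\Acris(S)\to W(S)$ is an isomorphism.
\end{thm}

\begin{proof}
Write $A=\Acris(S)$ and $J=\ker(S^\flat\to S)$.

We first show that $A/p\to S$ is an isomorphism. Let $\theta:S^\flat\to A/p$ be the reduction of the map $W(S^\flat)\to A$. By the construction of the divided power envelope, the kernel of $A/p\to S$ is generated by the elements $\gamma_j(\theta(x))$ with $x\in J$ and $j\geq1$. So it suffices to show that $\theta(J)=0$. Given $x\in J$, let $r\in S$ be the image of $x^{1/p}$. Then $r^p=0$, so $r$ is $1$-decomposable. The element $\theta(x^{1/p})$ is a lift of $r$, and Lemma \ref{charp} gives $\theta(x)=\theta(x^{1/p})^p=0$.

Thus the kernel of $A\to S$ is $pA$, and $\beta$ is an isomorphism modulo $p$. For $n\geq1$, consider the maps
$$
S=A/pA\xrightarrow{\ p^n\ }p^nA/p^{n+1}A\xrightarrow{\ \beta\ }V^nW(S)/V^{n+1}W(S)=S.
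$$
The first map is surjective. By \eqref{multp}, the composition is $r\mapsto r^{p^n}$, so the second map is surjective too. If $r$ lies in the kernel of the composition, then $r$ is $n$-decomposable. Lemma \ref{power}, applied to $A\to S$ with $I=pA$, shows that $r$ is already killed by the first map. So the second map is bijective.

We have shown that $\beta$ is an isomorphism on all graded pieces of the $p$-adic filtrations. Both rings are $p$-adically complete and separated, so $\beta$ is an isomorphism.
\end{proof}

\begin{proof}[Proof of Theorem \ref{structure}]
Combine Proposition \ref{existence} and Theorem \ref{collapse}.
\end{proof}

For a semiperfect ring $R$, we can read this as a description of $W(R)$: it is the largest quotient of $\Acris(R)$ which survives in every extension of $R$.

\begin{cor}
Let $R$ be semiperfect. An element of $\Acris(R)$ lies in the kernel of $\beta$ if and only if it maps to zero in $\Acris(S)$ for some semiperfect ring $S$ containing $R$.
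\end{cor}

\begin{proof}
The map $\beta$ is natural, and $W(R)\to W(S)$ is injective when $R\to S$ is. This gives the ``if'' part. For the converse, take $S$ from Theorem \ref{structure}.
\end{proof}

\section{Applications to Dieudonn\'e theory.}

\subsection{Homomorphisms invisible to the crystal.}

The following fact is well known from the theory of displays. We include a proof which uses only Proposition \ref{formal}.

\begin{lem}\label{wittzero}
Let $f:\QZ\to\mup$ be a homomorphism over an $\F_p$-algebra $R$. The value of $\D(f)$ on $W_m(R)$ is zero for every $m$.
\end{lem}

\begin{proof}
In our chosen generators, this value is multiplication by an element $t(f)\in W_m(R)$. By Proposition \ref{formal}(1), the element $t(f)$ is additive in $f$ and natural in $R$. The functor
$$
R\longmapsto\Hom_R(\QZ,\mup)=\varprojlim_n\mu_{p^n}(R)
$$
is represented by the spectrum $T$ of the group algebra $\F_p[\QZ]$. So $t$ is a homomorphism of group schemes $T\to W_m$.

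A homomorphism $T\to\mathbb G_a$ is a primitive element of this group algebra, and a group algebra has no nonzero primitive elements. Since $W_m$ is an iterated extension of copies of $\mathbb G_a$, we get $t=0$.
\end{proof}

\begin{prop}\label{invisible}
Let $S$ be saturated. Then $\D(f)=0$ for every homomorphism $f:\QZ\to\mup$ over $S$. If $S$ is not reduced, then there are such homomorphisms of infinite order.
\end{prop}

\begin{proof}
By Theorem \ref{collapse}, the map $\Acris(S)/p^m\to W_m(S)$ is an isomorphism of pd thickenings. The first statement now follows from Lemmas \ref{wittzero} and \ref{test}.

If $S$ is not reduced, choose $r\neq0$ with $r^p=0$, and put $\zeta_1=1+r$. As $S$ is semiperfect, we can choose elements $\zeta_2,\zeta_3,\dots$ with $\zeta_{n+1}^p=\zeta_n$. They define a nonzero element of the torsion-free group $\Hom_S(\QZ,\mup)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(1)]
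Apply Proposition \ref{existence} to $R=\F_p[\varepsilon]/(\varepsilon^2)$. The resulting ring $S$ is saturated and not reduced. Each of its elements has a $p^e$-th power in $\F_p$ for some $e$. So $S$ is local with residue field $\F_p$, and its maximal ideal consists of nilpotent elements. Now apply Proposition \ref{invisible}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{criterion}]
1. Let $R\to S$ be injective. Then $W_m(R)\to W_m(S)$ is injective. The value of $\D(f)$ on $W_m(R)$ is a map of finite projective modules, so it vanishes if and only if its base change to $W_m(S)$ does. This gives the ``only if'' part. For the converse, take $S$ from Theorem \ref{structure} and apply Lemma \ref{test}.

2. Suppose first that $H^\vee$ has connected fibers. Let $f:G_Y\to H_Y$ satisfy $\D(f)=0$; we may assume that $Y$ is affine. The Tate module $Y'=\varprojlim G_Y[p^n]$ is an affine scheme, and it carries a universal homomorphism $v:\QZ\to G_{Y'}$. The dual of $f\circ v$ is a homomorphism $H^\vee_{Y'}\to\mup$ between groups with connected fibers. It induces zero on crystals by Proposition \ref{formal}(3), so it is zero by Proposition \ref{displays}. This means that the composition
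$$
Y'\longrightarrow G_Y[p^n]\xrightarrow{\ f\ }H_Y[p^n]
$$
is zero for all $n$. The first map is faithfully flat, so $f=0$. If instead $G$ has connected fibers, we apply the same argument to $f^\vee$.

Conversely, suppose that each of $G$ and $H^\vee$ has a disconnected fiber. The number of geometric points in the fibers of a finite locally free scheme cannot increase under specialization. So both groups are disconnected over an algebraic closure $K$ of the residue field at the generic point of $X$. Hence $\QZ$ is a direct summand of $G_K$, and $\mup$ is a direct summand of $H_K$. Let $S$ be a saturated ring containing $K[\varepsilon]/(\varepsilon^2)$, and let $f\neq0$ be given by Proposition \ref{invisible}. The composition
$$
G_S\longrightarrow\QZ\xrightarrow{\ f\ }\mup\longrightarrow H_S
$$
is nonzero, and it induces zero on crystals.
\end{proof}

\subsection{Non-isogenous groups with the same crystal.}

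Let $S$ and $f$ be as in the proof of Theorem \ref{main}(1). We use $f$ as a gluing datum along a loop in a curve.

\begin{construction}\label{gluing}
Let
$$
Y=\Spec\F_p[y,z]/\bigl(z(z-y^2+y)\bigr).
$$
This is a reduced curve with two components, each isomorphic to $\mathbb A^1$, which meet at $y=0$ and at $y=1$. It is covered by the connected open sets $U=\{y\neq0\}$ and $U'=\{y\neq1\}$. The intersection $U\cap U'$ has two connected components $Y_1$ and $Y_2$.

Put $G_0=\mup\oplus\QZ$, and let $\alpha$ be its automorphism $(a,b)\mapsto(a+f(b),b)$ over $S$. We define a $p$-divisible group $G$ over $X=Y\times\Spec S$ by gluing $G_0$ over $U_S$ to $G_0$ over $U'_S$, using the identity over $Y_{1,S}$ and $\alpha$ over $Y_{2,S}$.
\end{construction}

\begin{lem}\label{constant}
Every homomorphism $\QZ\to G_0$ over $U_S$ or over $U'_S$ is pulled back from $\Spec S$.
\end{lem}

\begin{proof}
We treat $U$; the argument for $U'$ is the same. The scheme $U_S$ is homeomorphic to $U$, so it is connected. The component $\QZ\to\QZ$ is therefore given by an element of $\Z_p$.

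The component $\QZ\to\mup$ is a compatible sequence of roots of unity $\zeta_n\in S\otimes_{\F_p}\Gamma$, where $\Gamma=\mathcal O(U)$. Each $\zeta_n$ is a $p^m$-th power for every $m$. Choosing an $\F_p$-basis of $S$, we see that it lies in
$$
\bigcap_m\bigl(S\otimes_{\F_p}\Gamma^{p^m}\bigr)=S\otimes_{\F_p}\bigcap_m\Gamma^{p^m}.
$$
A function in $\bigcap_m\Gamma^{p^m}$ restricts to an element of $\F_p$ on each irreducible component of $U$. Since $U$ is reduced and connected, this intersection is $\F_p$. So $\zeta_n\in S$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(2)]
Since $\D(f)=0$, the automorphism $\D(\alpha)$ is the identity. So the two identifications of $\D(G)$ with $\D(G_0)$, over $U_S$ and over $U'_S$, agree on the overlap. They glue to an isomorphism over $X$. It respects $F$, $V$ and the Hodge filtrations, because locally it comes from an isomorphism of $p$-divisible groups.

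Consider a homomorphism $\QZ\to G$ over $X$. By Lemma \ref{constant}, it is given over $U_S$ and $U'_S$ by pairs $(h,c)$ and $(h',c')$ in $\Hom_S(\QZ,\mup)\oplus\Z_p$. The gluing over $Y_{1,S}$ gives $(h',c')=(h,c)$, and the gluing over $Y_{2,S}$ gives $(h',c')=(h+cf,c)$. Hence $cf=0$, and so $c=0$.

It follows that on each geometric fiber, every homomorphism $G_0\to G$ defined over $X$ lands in the connected part of $G$. In particular, it is not an isogeny. As $X$ is quasi-compact, an isogeny $G\to G_0$ would give one in the opposite direction, so there is none.
\end{proof}

\subsection{Examples over finite rings.}

The vanishing of $\D(f)$ modulo a fixed power of $p$ involves only finitely many elements of the base ring. This lets us descend it.

\begin{proof}[Proof of Theorem \ref{finite}]
Let $S$ and $f=(\zeta_1,\zeta_2,\dots)$ be as in the proofs of Theorem \ref{main}(1) and Proposition \ref{invisible}, so that $\zeta_1\neq1$. Put $\zeta=\zeta_n$. It has order exactly $p^n$, and it defines a homomorphism $f_n:\Z/p^n\to\mu_{p^n}$ of the same order over any subring of $S$ containing $\zeta$. Every element of $S$ is the sum of an element of $\F_p$ and a nilpotent element. So $S$ is the filtered union of its finite local subrings $C$ containing $\zeta$.

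1. By Proposition \ref{formal}(2), the crystals of $\Z/p^n$ and $\mu_{p^n}$ have the value $B/p^n$ on a pd thickening $B$. So $\D(f_n)$ is determined by its values on pd thickenings killed by $p^n$. On such a thickening $B$, it is multiplication by an element $t_B\in B$, and these elements are compatible with maps of pd thickenings. If $B$ is a pd thickening of $S$, then $t_B=0$, because $f_n=f[p^n]$ over $S$ and $\D(f)=0$.

For each $C$, let $B(C)$ be the divided power envelope, compatible with the divided powers on $p$, of the surjection
$$
(\Z/p^n)[T_c\mid c\in C]\longrightarrow C,\qquad T_c\longmapsto c.
$$
It is a pd thickening of $C$, and it is functorial in $C$. The filtered colimit of the $B(C)$ is a pd thickening of $S$. The elements $t_{B(C)}$ vanish in this colimit, so $t_{B(C)}=0$ for some $C$. We fix such a $C$.

Let $B$ be a pd thickening of a $C$-algebra, killed by $p^n$. Choosing lifts to $B$ of the images of the elements of $C$, we get a map of pd thickenings $B(C)\to B$. Hence $t_B=0$. This shows that $\D(f_n)=0$ over $C$.

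2. Let $G$ be the extension of $\QZ$ by $\mup$ over $C$ with parameter $\zeta$. Explicitly,
$$
G[p^m]=\bigl\{(w,j)\in\mathbb G_m\times\Z\ \big|\ w^{p^m}=\zeta^j\bigr\}\big/\,\Z\cdot(\zeta,p^m),
$$
with transition maps $(w,j)\mapsto(w,pj)$. Since $\zeta^{p^n}=1$, the formula $g(w,j)=w^{p^n}$ defines a homomorphism $g:G\to\mup$. On $G[p^n]$ it sends $(w,j)$ to $\zeta^j$. In other words, $g[p^n]$ is the composition
$$
G[p^n]\longrightarrow\Z/p^n\xrightarrow{\ f_n\ }\mu_{p^n}.
$$
By part 1, we have $\D(g[p^n])=0$, which means that $\D(g)$ is zero modulo $p^n$. The first map in this composition is an epimorphism, so $g[p^n]$ has order $p^n$. Therefore $g$ is not divisible by $p$.
\end{proof}

\end{document}
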